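# Guarding Polygons Within a Factor of Four in Fixed-Parameter Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that guards a simple polygon with at most $4\,\mathrm{OPT}$ point guards, in time $f(\mathrm{OPT})$ times a polynomial in the input size. Vision is standard, every point is guarded, and no general position is assumed. The ratio remains 4 when the number of holes is a second parameter. The algorithm rests on a general theorem: Set Cover with dual shatter function $O(m^d)$ has a fixed-parameter $(d+1)$-approximation. Thus bounded VC-dimension always gives a constant ratio in fixed-parameter time. Under the Exponential Time Hypothesis, the ratio $d+1$ is optimal for every $d$.

## 1 Introduction

The art gallery problem asks for a smallest set of points ("guards") that together see a given polygon $P$. It is a set cover problem with infinitely many elements and sets, and it is hard in several senses. It is APX-hard [13] and $\exists\mathbb R$-complete [1]. It is also W[1]-hard in the number $k$ of guards, even in simple polygons [6]. The known exact algorithm takes $n^{O(k)}$ time [12], and the established approximation ratios are logarithmic.

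Das, Filtser, Katz and Mitchell [10] reached a constant ratio by changing what it means to see. Their guards must see $\alpha$-robustly, their ratio depends on $\alpha$, and their output is less robust than the optimum with which it is compared.

In this paper we obtain a constant ratio for the original problem. The price is a factor in the running time that depends only on the numbers of guards and holes. The argument applies to every set system of bounded VC-dimension.

**Our techniques and results.** An algorithm runs in *fixed-parameter time* if it takes $f(k)N^{O(1)}$ steps on inputs of size $N$, for a computable function $f$.

(1) Suppose that any $m$ sets of a set system divide the elements into $O(m^d)$ classes. If $k$ sets cover all elements, we find a cover by $(d+1)k$ sets in time $k^{O(k)}N^{O(1)}$ (Theorem 5). We compute many families of $k$ sets such that each element is missed by only a small fraction of them. A fractional Helly argument then shows that some $d+1$ of these families cover everything. The number $d+1$ does not grow with $k$, because taking $k$-fold unions leaves the exponent $d$ unchanged.

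(2) Under the Exponential Time Hypothesis (ETH), the ratio $d+1$ cannot be lowered, for any integer $d\ge1$ (Theorem 7).

(3) We compute at most $4\,\mathrm{OPT}$ guards for a polygon with $h$ holes in time
$$2^{\mathrm{poly}(\mathrm{OPT})}\,(h+1)^{O(\mathrm{OPT})}\,N^{O(1)}$$
(Theorem 13). We show that visibility regions have exponent $d=3$, and use (1) to guard all but a tiny area. We then move the guards slightly, to algebraic positions from which they see everything.

Three technical proofs are deferred to the appendix.

**Related Work.** Efrat and Har-Peled [12] gave an $O(\log\mathrm{OPT})$-approximation for guards on a grid. Bonnet and Miltzow [5] obtained this ratio for point guards in simple polygons, under general position assumptions. King and Kirkpatrick [18] achieved $O(\log\log\mathrm{OPT})$ for guards on the boundary. Elbassioni [14] used reweighting to guard all but a small fraction of the area, with a logarithmic ratio. A preprint [23] announces a constant ratio for point guards. We know of no confirmation of it, and the later paper [10] describes even an unconditional logarithmic ratio as unknown.

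For set systems of bounded VC-dimension, Brönnimann and Goodrich [8] gave an $O(\log k)$-approximation. The exact problem is W[1]-hard already in VC-dimension two [7]. Without a bound on the dimension, no ratio depending only on $k$ is achievable in fixed-parameter time unless $\mathrm{FPT}=\mathrm{W[1]}$ [17]. To our knowledge, no fixed-parameter ratio $o(\log k)$ was known for bounded VC-dimension; see the survey [15].

The three ingredients of Theorem 5 are known separately. Badanidiyuru, Kleinberg and Lee [2] showed that almost all of the weight can be covered with $k$ sets in fixed-parameter time. Doubling the weights of violated constraints is due to Clarkson [9]. Lemma 2 is Matoušek's fractional Helly theorem [19], with his proof, applied to complements of $k$-fold unions. A related combination of minimax and dual VC-dimension underlies the compression schemes of Moran and Yehudayoff [21].

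## 2 Set systems with few signatures

Let $\mathcal F$ be a family of subsets of a set $U$. A subfamily *misses* an element if none of its sets contains it.

**Definition 1.** The *signature* of $u\in U$ with respect to $\mathcal G\subseteq\mathcal F$ is $\{S\in\mathcal G: u\in S\}$. For integers $c,d\ge1$, the system $(U,\mathcal F)$ is *$(c,d)$-bounded* if, for all $m\ge1$, every subfamily of at most $m$ sets gives rise to at most $cm^d$ signatures.

In other words, the dual shatter function is at most $cm^d$. Throughout this section the system is $(c,d)$-bounded, $k$ is a positive integer, and
$$T=2c(d+1)^{d+1}k^d+1,\qquad \delta=\frac1{4T}.$$

### 2.1 From near-covers to a cover

**Lemma 2.** *Let $X_1,\dots,X_R\subseteq\mathcal F$ have at most $k$ sets each. Let $U'$ be the set of elements missed by at most $2\delta R$ of them. Then some $d+1$ of the $X_i$, not necessarily distinct, together cover $U'$.*

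*Proof.* Suppose not. For each $(d+1)$-tuple of indices, fix an element of $U'$ missed by all the corresponding families.

Draw $j_1,\dots,j_T$ independently and uniformly from $\{1,\dots,R\}$. For each $I\subseteq\{1,\dots,T\}$ of size $d+1$, let $u_I$ be the element fixed for $(j_t)_{t\in I}$. Call $I$ *exact* if
$$\{t: X_{j_t}\text{ misses }u_I\}=I.$$
For $t\notin I$, the index $j_t$ is independent of $u_I$, so $X_{j_t}$ misses $u_I$ with probability at most $2\delta$. Hence $I$ is exact with probability at least $1-2\delta T=1/2$.

In some outcome, at least half of the sets $I$ are exact. Their elements $u_I$ have distinct signatures with respect to $X_{j_1}\cup\dots\cup X_{j_T}$, a family of at most $kT$ sets. Therefore
$$\frac12\Big(\frac T{d+1}\Big)^{d+1}\le\frac12\binom T{d+1}\le c(kT)^d,$$
which contradicts the choice of $T$. ∎

### 2.2 Computing near-covers

**Lemma 3.** *Let $(U,\mathcal F)$ be finite and explicitly given, with a rational probability measure $\mu$ on $U$. Suppose that the sets of $\mathcal F$ have at most $c'm^{d'}$ distinct intersections with any set of $m\ge1$ elements. Given $0<\gamma\le1/2$, one can either find at most $k$ sets that miss measure at most $\gamma$, or conclude that no $k$ sets cover $U$. For fixed $d'$, this takes $(c'k/\gamma)^{O(k)}N^{O(1)}$ time.*

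*Proof.* Scan $\mathcal F$, and keep a set if its symmetric difference with every set kept so far has measure greater than $\gamma/k$. Every set is then within $\gamma/k$ of a kept set. So if $k$ sets cover $U$, some family of at most $k$ kept sets misses measure at most $\gamma$. We try all such families.

It remains to bound the number $M$ of kept sets, which we do by the standard sampling argument. Assume $M\ge2$, and sample $m=\lceil(2k/\gamma)\ln M\rceil$ elements from $\mu$. Two kept sets agree on the sample with probability at most $M^{-2}$. Some sample therefore distinguishes all of them, and $M\le c'm^{d'}$. This gives $M\le(c'k/\gamma)^{O(1)}$. ∎

**The algorithm.** Algorithm 1 takes a probability measure $\mu$ on $U$ and a number $0<\eta<1$. We will use it for both finite and infinite $U$.

> **Algorithm 1:** AlmostCover$(\mu,k,\eta)$
>
> 1. Set $R=\lceil12T\ln(1/\eta)\rceil$, and $w(u)=1$ for all $u\in U$.
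> 2. For $i=1,\dots,R$:
>    - Find a family $X_i$ of at most $k$ sets that misses at most a $\delta$-fraction of the measure $w\,d\mu$, or stop with the conclusion that no $k$ sets cover $U$.
>    - Double $w(u)$ for every $u$ missed by $X_i$.
> 3. Among all unions of at most $d+1$ of the $X_i$, return one that misses the least $\mu$-measure.

**Lemma 4.** *A family returned by Algorithm 1 has at most $(d+1)k$ sets and misses $\mu$-measure at most $\eta$.*

*Proof.* Each round multiplies $\int w\,d\mu$ by at most $1+\delta$, so its final value is at most $e^{\delta R}$. An element outside the set $U'$ of Lemma 2 has final weight at least $4^{\delta R}$. Thus
$$\mu(U\setminus U')\le(e/4)^{\delta R}\le e^{-\delta R/3}\le\eta.$$
By Lemma 2, one of the unions considered in step 3 covers $U'$. ∎

### 2.3 Covering a discrete set of elements

**Theorem 5.** *Fix $c$ and $d$. Given a finite $(c,d)$-bounded set system and an integer $k$, one can deterministically find a cover by at most $(d+1)k$ sets, or conclude that there is no cover by $k$ sets, in time $k^{O(k)}N^{O(1)}$.*

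*Proof.* If $\mathcal F$ shatters $2^j$ elements, then some $j$ sets give them $2^j$ distinct signatures, so $2^j\le cj^d$. Hence the VC-dimension is bounded in terms of $c$ and $d$. By the Sauer–Shelah lemma, Lemma 3 applies with constants $c',d'$.

Run Algorithm 1 with the uniform measure and $\eta=1/(2|U|)$, using Lemma 3 with $\gamma=\delta$ in each round. By Lemma 4 the output misses no element. There are $R=O(k^d\log(2|U|))$ rounds, the weights have $O(R)$ bits, and step 3 examines at most $R^{d+1}$ unions. ∎

The Sauer–Shelah lemma and the standard bound on sign patterns of polynomials (see [20]) give the following cases.

**Corollary 6.** *Each of the following problems has a $(d+1)$-approximation in fixed-parameter time:*

- *Hitting Set in VC-dimension $d$;*
- *Dominating Set in graphs whose closed neighborhoods have VC-dimension $d$;*
- *covering a finite point set in $\mathbb R^d$ by given semialgebraic sets of constant description complexity.*

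For example, the ratio in the plane is 3, whether the sets are triangles, strips or ellipses.

### 2.4 Hardness

**Theorem 7.** *Assume ETH. For every integer $d\ge1$ and every $0<\varepsilon<1$ there is a constant $c$ with the following property. No fixed-parameter algorithm distinguishes $(c,d)$-bounded systems that have a cover by $k$ sets from those that have no cover by at most $(d+1-\varepsilon)k$ sets.*

*Proof.* An instance of Label Cover consists of a bipartite multigraph, a label set $\Sigma_v$ for each vertex $v$, and a map $\pi_{e,v}:\Sigma_v\to\Sigma$ for each edge $e$ and endpoint $v$. A labeling *satisfies* $e$ if the labels of its two endpoints have the same image.

Appendix A.1 derives the following from [11, 16, 22]. Under ETH, for every $\sigma>0$ there is a $\Delta$ such that no fixed-parameter algorithm distinguishes satisfiable $\Delta$-regular instances with $k$ vertices from those in which every labeling satisfies at most a $\sigma$-fraction of the edges.

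Put $\rho=\varepsilon/(d+1)$ and $B=2(d+1)/\rho$, and take $\sigma<\rho/(2dB)$. Create a set $(v,a)$ for each vertex $v$ and label $a\in\Sigma_v$. Create an element $(e,v,Z)$ for each edge $e$, each endpoint $v$ of $e$, and each $Z\subseteq\Sigma$ with $|Z|\le d$. If $v'$ is the other endpoint, this element belongs exactly to

- the sets $(v,a)$ with $\pi_{e,v}(a)\notin Z$, and
- the sets $(v',a')$ with $\pi_{e,v'}(a')\in Z$.

The system has polynomial size. A labeling that satisfies all edges gives a cover by $k$ sets.

Conversely, take a cover by at most $(d+1-\varepsilon)k$ sets, and let $L_v$ be the list of labels it uses at $v$. At least a $\rho$-fraction of the vertices have $|L_v|\le d$, and at most a $\rho/2$-fraction have $|L_v|>B$. By regularity, at least a $\rho/2$-fraction of the edges $e$ have endpoints $v,v'$ with $|L_v|\le d$ and $|L_{v'}|\le B$.

For such an edge, the element $(e,v,\pi_{e,v}(L_v))$ lies in no chosen set of $v$. So it lies in a chosen set of $v'$, and the two lists contain a pair of labels satisfying $e$. Choosing labels at random from the lists now satisfies an expected fraction at least $\rho/(2dB)>\sigma$ of the edges.

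Finally, consider $m$ sets, of which $m_e$ belong to the endpoints of $e$. Then $\sum_em_e=\Delta m$. The signature of $(e,v,Z)$ is determined by $e$, $v$, and the intersection of $Z$ with the at most $m_e$ relevant images. The number of signatures is therefore at most
$$1+2\sum_{e:\,m_e\ge1}(m_e+1)^d\le1+2^{d+1}\Delta m^d.\qquad∎$$

## 3 A 4-approximation for guarding a polygon

Let $P$ be a closed polygon with $n$ vertices and $h\ge0$ holes. Its vertices have integer coordinates of absolute value at most $2^L$, where $L\ge1$; rational input can be scaled to this form. A point $g$ *sees* $p$ if the segment $gp$ lies in $P$, and $\mathrm{Vis}(g)$ is the set of points that $g$ sees.

For a finite point set $Y$, let $\mathcal A(Y)$ be the arrangement of the lines supporting the edges of $P$ and the lines joining points of $Y$ to vertices of $P$. For each $y\in Y$, the region $\mathrm{Vis}(y)$ is a closed union of vertices, edges and cells of $\mathcal A(Y)$.

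### 3.1 Counting signatures

**Lemma 8.** *The points of $P$ have $O((h+1)^3m^3)$ signatures with respect to the visibility regions of $m$ guards.*

*Proof.* Pick one point for each signature, and push the boundary of $P$ slightly outward. A segment from a guard to a picked point now either lies in the interior of $P$ or still has a point outside $P$. So the signatures survive all small perturbations. Place a *marker* inside each hole. We may assume that the guards are interior, and that no three of the guards, vertices and markers are collinear.

The winding number of a closed curve in $P$ is constant on each hole and is zero outside the outer boundary. This gives:

> (∗) If a closed curve in $P$ has winding number zero around every marker, then every point around which it has nonzero winding number lies in $P$.

The components of $P\setminus\mathrm{Vis}(g)$ are the *pockets* of $g$. They are separated from $\mathrm{Vis}(g)$ by *windows*, which are chords that start at a reflex vertex and point directly away from $g$. No two windows overlap in a segment.

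If there are no windows, there is one signature. Otherwise, every face of the subdivision of $P$ by all windows has a boundary edge on a window of some guard $g$. Take a *generic* point $p$ on this edge: one that is interior to $P$, on no other window, and on no line joining a guard to another guard or a marker. The signature of the face is that of $p$, with or without $g$. So it suffices to count the pairs $(g,\text{signature of }p)$ for generic points $p$ on windows of $g$.

Call a window *plain* if its pocket contains no guard and has no other window.

*Windows that are not plain.* A pocket with $j$ windows accounts for $j-1$ independent cycles of $P$. So the pockets of $g$ with several windows have at most $2h$ windows in total, and $g$ has at most $m+2h$ windows that are not plain.

A guard $z$ sees at most $h+1$ intervals of a window. Indeed, each gap between consecutive intervals spans with $z$ a triangle containing a hole, and these triangles have disjoint interiors. The windows that are not plain thus contribute $O(m\cdot(m+h)\cdot m(h+1))$ pairs.

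*Plain windows.* Let $p$ be generic on a plain window of $g$. By symmetry, assume that the pocket adjoins the window on the left of the directed line $\overrightarrow{gp}$. A segment in $P$ that leaves $p$ to the left enters the pocket and cannot leave it. So every other guard that sees $p$ lies strictly to the right of $\overrightarrow{gp}$.

If there is no such guard, the signature is $\{g\}$. Otherwise, let $g'$ be the one that maximizes the angle $\angle gpg'$. Every further guard that sees $p$ lies in the open wedge
$$W(p)=\{z: z\text{ is right of }\overrightarrow{gp}\text{ and left of }\overrightarrow{g'p}\}.$$

Fix $g$ and $g'$. Rotate the plane so that they lie on a horizontal line, with $g$ to the left of $g'$. All corresponding points $p$ lie above this line. The lines joining $g$ and $g'$ to the markers divide these points into at most $(h+1)^2$ classes. Let $A$ be one class. For $p,q\in A$, neither triangle $gpq$ nor triangle $g'pq$ contains a marker. It remains to show that $A$ has $O(m(h+1))$ signatures.

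*Step 1: $A$ is linearly ordered.* Let $\theta(p),\theta'(p)\in(0,\pi)$ be the polar angles of $p-g$ and $p-g'$. Write $p\preceq q$ if $\theta(p)\ge\theta(q)$ and $\theta'(p)\ge\theta'(q)$.

Suppose that $p,q\in A$ are incomparable. Then one of them, say $q$, lies strictly inside the triangle $gg'p$. The quadrilateral $gpg'q$ has its boundary in $P$ and contains no marker, so it lies in $P$ by (∗). It contains the part of the triangle $gg'p$ to the left of $\overrightarrow{gq}$. Hence $g$ sees the points immediately to the left of $q$. But these points lie in a pocket of $g$, a contradiction.

*Step 2: a guard $z\ne g,g'$ sees at most $h+1$ intervals of $A$.* It can see only points of $A_z=\{p\in A: z\in W(p)\}$. If $p_1\preceq q\preceq p_2$, then $q-g$ is a nonnegative combination of $p_1-g$ and $p_2-g$, and likewise for $g'$. It follows that $A_z$ is an interval of $A$.

For $q\in A_z$ we have $q-z=a(q-g)+b(q-g')$ with $a,b>0$. Thus, for every point $y$,
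$$\det(q-z,\,y-q)=a\det(q-g,\,y-q)+b\det(q-g',\,y-q).$$
Consequently:

> (∗∗) The guard $g$ and all $p\prec q$ lie strictly left of $\overrightarrow{zq}$. The guard $g'$ and all $p\succ q$ lie strictly right of it.

In particular, the direction from $z$ turns monotonically along $A_z$, by less than $\pi$ between any two points. So the lines joining $z$ to the markers cut $A_z$ into at most $h+1$ subintervals.

Let $p_1\prec q\prec p_2$ lie in one subinterval, and suppose that $z$ sees $p_1$ and $p_2$. The closed curve
$$z\to p_1\to g\to q\to g'\to p_2\to z$$
lies in $P$. By (∗∗), it goes from $z$ to $q$ on one side of the line $zq$ and returns on the other. Its winding number around each interior point of the segment $zq$ is therefore $\pm1$.

This curve is also the sum of the oriented triangles $zp_1q$, $zqp_2$, $p_1gq$ and $qg'p_2$, none of which contains a marker. By (∗), $z$ sees $q$. So $z$ sees an interval within each subinterval, which completes Step 2.

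The $m$ guards therefore define at most $m(h+1)$ intervals of $A$, and hence $O(m(h+1))$ signatures. ∎

### 3.2 Guarding all but a tiny area

**Lemma 9.** *Given $k$ and $0<\eta\le1/2$, one can either conclude that $\mathrm{OPT}>k$, or find at most $4k$ rational points of $P$ that see all but an $\eta$-fraction of its area. The running time is $(2k(h+1))^{O(k)}\,\mathrm{poly}(n,L,\log(1/\eta))$.*

*Proof.* By Lemma 8, the system $(P,\{\mathrm{Vis}(g):g\in P\})$ is $(c,3)$-bounded with $c=O((h+1)^3)$. Run Algorithm 1 with normalized area as the measure. By Lemma 4, it suffices to implement a round so that bit lengths do not grow from one round to the next. Below, the *weight* of a region is the integral of $w$ over it with respect to area. The total weight is at least $1/2$.

*Witnesses.* Let $Y$ be the set of guards found in earlier rounds. Triangulate the cells of $\mathcal A(Y)$ inside $P$. This gives at most $N_0=O((nkR)^2)$ triangles. In the interior of each, $w$ is a constant between $1$ and $2^R$.

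Divide each triangle into $s^2$ congruent *tiles* by lines parallel to its sides, where $s=\lceil12nk/\delta\rceil$. Discard the tiles of area less than
$$a_0=\frac{\delta}{8\cdot2^RN_0s^2}.$$
Together they carry at most a $\delta/4$-fraction of the weight.

The centroid of a remaining tile is at distance $\Omega(a_02^{-L})$ from its boundary. We can therefore round it to an interior point of the tile with $b=O(L+\log(1/a_0))$ bits. Call this point the *witness* of the tile, and give it the tile's weight. The number $b$ does not depend on the round.

*Candidates.* Let $W$ be the set of witnesses. The *candidates* are the vertices of $\mathcal A(W)$ in $P$, and they have $O(b)$ bits.

For any $g\in P$, the points of $P$ that see all witnesses seen by $g$ form a nonempty compact union of faces of $\mathcal A(W)$. This union contains a candidate. So if $\mathrm{OPT}\le k$, then $k$ candidates see $W$.

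Visibility is symmetric, so Lemma 8 lets us apply Lemma 3 to the witnesses and candidates, with $c'=c$, $d'=3$ and $\gamma=\delta/4$. Either we conclude that $\mathrm{OPT}>k$, or we obtain a set $X_i$ of at most $k$ candidates that misses at most a $\delta/4$-fraction of the witness weight.

*Error.* Suppose that $g\in X_i$ sees the witness of a tile but not the whole tile. Then a line through $g$ and a vertex of $P$ meets the interior of the tile. There are at most $nk$ such lines in all, and each meets the interiors of at most $3s$ of the $s^2$ tiles of a triangle. These tiles carry at most a $3nk/s\le\delta/4$ fraction of the weight. In total, $X_i$ misses at most a $3\delta/4$-fraction.

Step 3 of Algorithm 1 computes at most $R^4$ areas of rational polygonal regions, each in polynomial time. ∎

### 3.3 Moving the guards to an exact solution

A very small unseen area suggests that certain polynomials in the guards' coordinates ought to vanish. We make them vanish. There may be many of them, but they have bounded degree, so they span a space of dimension $\mathrm{poly}(k)$.

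Write $x=(g_1,\dots,g_{4k})\in\mathbb R^{8k}$, repeating guards if necessary, and define
$$\Phi(x)=\max_{p\in P}\ \min_i\ \max_{y\in g_ip}\ \mathrm{dist}(y,P).$$
The function $\Phi$ is 1-Lipschitz. It is zero exactly when those $g_i$ that lie in $P$ guard $P$.

If the guards see all but an $\eta$-fraction of $P$, with $\eta\le2^{-2L-4}$, then
$$\Phi(x)\le2^{2L+4}\sqrt\eta.\tag{1}$$
Indeed, each $p\in P$ lies in a triangle contained in $P$ that has area at least $1/2$ and diameter at most $2^{L+2}$. Shrink this triangle about $p$ by the factor $2^{L+2}\sqrt\eta$. Its area still exceeds $4^{L+1}\eta$, so it contains a point that is seen.

Let $\mathcal Q$ be the set of polynomials in $x$ that can be built from the variables, the vertex coordinates and $1$ by at most $c_0$ additions, subtractions and multiplications. Here $c_0$ is a sufficiently large absolute constant. The set $\mathcal Q$ has $(n+k)^{O(1)}$ members, of bounded degree and with $O(L)$-bit integer coefficients. They lie in a vector space of dimension $M=\mathrm{poly}(k)$.

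For a sufficiently large absolute integer constant $c_1$, every member of $\mathcal Q$ is $2^{c_1L}$-Lipschitz on the box $\|x\|_\infty\le2^{L+1}$, and the following claims hold. They are proved in Appendix A.2.

**Claim 10.** *Let $\beta\ge L$ and $\|x\|_\infty\le2^{L+1}$. Suppose that every $q\in\mathcal Q$ satisfies $q(x)=0$ or $|q(x)|\ge2^{-\beta}$. Then $\Phi(x)=0$ or $\Phi(x)\ge2^{-c_1\beta}$.*

**Claim 11.** *There is a computable integer $\Lambda=2^{\mathrm{poly}(k)}$ with the following property. Let $\beta\ge L$ be an integer and let $\|x\|_\infty\le2^L$. Suppose that $q_1,\dots,q_r\in\mathcal Q$, with $r\le M$, all satisfy $|q_i(x)|\le2^{-\Lambda\beta}$. Then they have a common real zero at distance less than $2^{-3c_1\beta}$ from $x$.*

Put $\beta_j=\Lambda^jL$ for $0\le j\le M+1$.

**Lemma 12.** *Given a rational $x\in P^{4k}$ with $\Phi(x)\le2^{-3c_1\beta_M}$, one can compute an algebraic point $x'$ with $\Phi(x')=0$. The time is $2^{\mathrm{poly}(k)}$ times a polynomial in $n$, $L$ and the bit length of $x$.*

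*Proof.* Let $V_j$ be the linear span of $\{q\in\mathcal Q:|q(x)|\le2^{-\beta_j}\}$. Then $V_0\supseteq\dots\supseteq V_{M+1}$, so $V_j=V_{j+1}$ for some $j\le M$. Choose a basis $q_1,\dots,q_r$ of this space among the polynomials of $\mathcal Q$ with $|q(x)|\le2^{-\beta_{j+1}}$.

By Claim 11, these polynomials have a common zero $x'$ with $\|x'-x\|<\varepsilon:=2^{-3c_1\beta_j}$. Such a point is described by two polynomial conditions of bounded degree in $8k$ variables:
$$\sum_iq_i(x')^2=0,\qquad\|x'-x\|^2<\varepsilon^2.$$
A solution can be computed in time $2^{O(k)}$ times a polynomial in the bit length of these conditions [3, Theorem 13.22].

Every $q\in\mathcal Q$ with $|q(x)|\le2^{-\beta_j}$ belongs to $V_j$, and so vanishes at $x'$. Every other $q\in\mathcal Q$ satisfies
$$|q(x')|\ge2^{-\beta_j}-2^{c_1L}\varepsilon\ge2^{-2\beta_j}.$$
By Claim 10, either $\Phi(x')=0$ or $\Phi(x')\ge2^{-2c_1\beta_j}$. The second alternative is impossible, since
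$$\Phi(x')<\Phi(x)+\varepsilon\le2\varepsilon\le2^{-2c_1\beta_j}.\qquad∎$$

**Theorem 13.** *Given a polygon $P$ with $n$ vertices, $h$ holes and $L$-bit integer coordinates, one can deterministically compute at most $4\,\mathrm{OPT}$ points that guard all of $P$, in time*
$$2^{\mathrm{poly}(\mathrm{OPT})}\,(h+1)^{O(\mathrm{OPT})}\,(nL)^{O(1)}.$$
*The coordinates of the guards are real algebraic numbers, given exactly.*

*Proof.* For $k=1,2,\dots$, apply Lemma 9 with $\eta=2^{-6c_1\beta_M-4L-8}$. Note that $\log(1/\eta)=2^{\mathrm{poly}(k)}L$. For some $k\le\mathrm{OPT}$ the lemma returns guards $x$. By (1), they satisfy the hypothesis of Lemma 12. Compute $x'$ and output those of its points that lie in $P$. ∎

## 4 Extensions and limits

**Costs.** Theorem 5 extends to sets with nonnegative costs. In Lemma 3, scan the sets in order of increasing cost, so that each set is close to a kept set that costs no more. Return the cheapest family that qualifies. The final cover then costs at most $d+1$ times as much as the cheapest cover by at most $k$ sets.

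**Prescribed guard positions.** Suppose the guards must belong to a given finite set $Y$, such as the vertices. Take one element for each face of $\mathcal A(Y)$ inside $P$. Lemmas 3, 4 and 8 then give a 4-approximation in time $(2k(h+1))^{O(k)}N^{O(1)}$, without algebraic numbers.

**Holes.** The number of holes cannot be dropped as a parameter. The reduction of [13] from Set Cover to polygons with holes preserves the optimum up to a constant factor. By [17], a constant ratio in time $f(k)N^{O(1)}$ would therefore imply $\mathrm{FPT}=\mathrm{W[1]}$.

**The constant.** Theorem 7 concerns general set systems and does not show that 4 is optimal for polygons. We leave the best fixed-parameter ratio for simple polygons open.

## References

[1] M. Abrahamsen, A. Adamaszek, T. Miltzow. The art gallery problem is $\exists\mathbb R$-complete. *J. ACM*, 2022.

[2] A. Badanidiyuru, R. Kleinberg, H. Lee. Approximating low-dimensional coverage problems. *SoCG*, 2012.

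[3] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd edition. Springer, 2006.

[4] C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.*, 1991.

[5] É. Bonnet, T. Miltzow. An approximation algorithm for the art gallery problem. *SoCG*, 2017.

[6] É. Bonnet, T. Miltzow. Parameterized hardness of art gallery problems. *ACM Trans. Algorithms*, 2020.

[7] K. Bringmann, L. Kozma, S. Moran, N. S. Narayanaswamy. Hitting set for hypergraphs of low VC-dimension. *ESA*, 2016.

[8] H. Brönnimann, M. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.*, 1995.

[9] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.

[10] R. Das, O. Filtser, M. J. Katz, J. S. B. Mitchell. Robustly guarding polygons. *SoCG*, 2024.

[11] I. Dinur. The PCP theorem by gap amplification. *J. ACM*, 2007.

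[12] A. Efrat, S. Har-Peled. Guarding galleries and terrains. *Inf. Process. Lett.*, 2006.

[13] S. Eidenbenz, C. Stamm, P. Widmayer. Inapproximability results for guarding polygons and terrains. *Algorithmica*, 2001.

[14] K. Elbassioni. A deterministic bicriteria approximation algorithm for the art gallery problem. arXiv:2512.23297. See also arXiv:1610.03812.

[15] A. E. Feldmann, Karthik C. S., E. Lee, P. Manurangsi. A survey on approximation in parameterized complexity: hardness and algorithms. *Algorithms*, 2020.

[16] V. Guruswami, B. Lin, X. Ren, Y. Sun, K. Wu. Parameterized inapproximability hypothesis under exponential time hypothesis. *STOC*, 2024.

[17] Karthik C. S., B. Laekhanukit, P. Manurangsi. On the parameterized complexity of approximating dominating set. *J. ACM*, 2019.

[18] J. King, D. Kirkpatrick. Improved approximation for guarding simple galleries from the perimeter. *Discrete Comput. Geom.*, 2011.

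[19] J. Matoušek. Bounded VC-dimension implies a fractional Helly theorem. *Discrete Comput. Geom.*, 2004.

[20] J. Matoušek. *Lectures on Discrete Geometry*. Springer, 2002.

[21] S. Moran, A. Yehudayoff. Sample compression schemes for VC classes. *J. ACM*, 2016.

[22] A. Rao. Parallel repetition in projection games and a concentration bound. *SIAM J. Comput.*, 2011.

[23] A. Vaezi, M. Ghodsi. A constant-factor approximation algorithm for point guarding an art gallery. arXiv:2112.01104.

## A Missing proofs

### A.1 The Label Cover problem of Section 2.4

We use three published results. The *value* of an instance is the largest fraction of its constraints that can be satisfied simultaneously.

- Under ETH, there is a $\gamma>0$ such that no fixed-parameter algorithm distinguishes binary constraint systems of value 1 from those of value at most $1-\gamma$ [16]. The parameter is the size of the constraint graph, and the alphabet is part of the input.
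- The constraint graph can be made $\Delta_0$-regular for an absolute constant $\Delta_0$ [4, 11]. This preserves value 1 and changes the size and the gap by constant factors independent of the alphabet.
- For every $\gamma',\sigma>0$ there is a $t$, independent of the alphabet, such that the $t$-fold parallel repetition of a projection game of value at most $1-\gamma'$ has value at most $\sigma$ [22].

Start with a $\Delta_0$-regular system. If some constraint has no satisfying pair, reject. Otherwise form the projection game with a left vertex for each constraint, labeled by its satisfying pairs, and a right vertex for each variable. This preserves value 1 and at least half of the gap. The left degree is 2 and the right degree is $\Delta_0$.

Repeat this game $t$ times in parallel. Then replace each left vertex by $2^t$ copies and each right vertex by $\Delta_0^t$ copies, and replace each edge by all edges between copies of its endpoints. The result is $(2\Delta_0)^t$-regular. Copying does not change the value, as one sees by selecting a random copy of each vertex. The instance has polynomial size, and its number of vertices depends only on $t$ and the original constraint graph. ∎

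### A.2 Proofs for Section 3.3

**Proof of Claim 10.** Suppose $\Phi(x)>0$. The unseen part of $P$ is nonempty and relatively open, so it contains a cell of $\mathcal A(\{g_1,\dots,g_{4k}\})$. Let $p$ be the centroid of three vertices of this cell. Then $p$ is unseen.

For each $i$, take a maximal subsegment of $g_ip$ outside $P$, and let $y$ be its midpoint. Each endpoint of this subsegment is $g_i$ or a transversal crossing of the line $g_ip$ with the line of an edge. The number $\mathrm{dist}(y,P)^2$ is positive, and it is the squared distance from $y$ to a vertex or to the line of an edge.

This number is thus obtained from coordinates of guards and vertices by a bounded number of arithmetic operations. For $c_0$ large enough it equals $q(x)/q'(x)$, where $q,q'\in\mathcal Q$ are both nonzero at $x$. Hence it is at least $2^{-\beta-O(L)}$. This holds for every $i$, so $\Phi(x)\ge2^{-c_1\beta}$. ∎

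**Proof of Claim 11.** This is an effective Łojasiewicz inequality. We derive it from the following form of quantifier elimination [3, Theorem 14.16]. Consider a formula with one free variable and two quantifier blocks of $s$ variables each, whose polynomials have bounded degree and $\tau$-bit integer coefficients. It is equivalent to a quantifier-free formula whose coefficients have $\tau2^{O(s^2)}$ bits.

Put $F=\sum_iq_i^2$ and $\varepsilon=2^{-3c_1\beta}$. Let $B$ be the set of points $y$ with $\|y\|_\infty\le2^L$ that have no real zero of $F$ at distance less than $\varepsilon$. We must show that $x\notin B$, so assume that $B$ is nonempty.

The set $B$ is compact and $F$ is positive on it, so $t_0=\min F(B)>0$. The set $F(B)\subset\mathbb R$ is defined by
$$\exists y\ \forall z:\quad\|y\|_\infty\le2^L\ \wedge\ F(y)=t\ \wedge\ \big(F(z)\ne0\ \vee\ \|y-z\|^2\ge\varepsilon^2\big).$$
Here $s=8k$ and, after clearing denominators, $\tau=O(\beta+\log M)$.

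As a boundary point of $F(B)$, the number $t_0$ is a root of a nonzero integer polynomial whose coefficients have $\beta2^{O(k^2)}$ bits. Cauchy's bound gives $t_0\ge2^{-\beta2^{O(k^2)}}$. For a suitable $\Lambda=2^{O(k^2)}$ we therefore have
$$F(x)\le M\,2^{-2\Lambda\beta}<t_0,$$
and so $x\notin B$. ∎
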